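\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\be}{\mathbf{E}}
\newcommand{\bp}{\mathbf{P}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ca}{\mathcal A}
\newcommand{\ch}{\mathcal H}
\newcommand{\ep}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\dd}{\mathrm{d}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
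\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[The de Moura--Lyra transition]{The metal--insulator transition\\ in the de Moura--Lyra model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The de Moura--Lyra model is the Anderson model on a chain of $N$ sites whose potential is a Fourier sum with random phases and power spectrum $k^{-\alpha}$. We prove that its eigenvectors pass from localized to extended exactly at $\alpha=2$, and that they typically occupy $N^{\alpha-1+o(1)}$ sites in the disputed range $1<\alpha<2$. Transfer matrices are treated as processes controlled by a discrete rough path, whose second order correction term is responsible for localization.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
The model and the debate about its phase diagram are presented in Section~\ref{sec:background}. Our theorem and the ideas behind it are in Section~\ref{sec:main}, and Section~\ref{sec:notation} fixes the conventions of the paper.

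\subsection{Background}\label{sec:background}
In dimension one, an i.i.d.\ potential localizes all eigenfunctions. In 1998, de Moura and Lyra \cite{ML} proposed that long range correlations could produce a metallic phase. Their Hamiltonian is
\[
(\ch\psi)_n=\psi_{n+1}+\psi_{n-1}+V_n\psi_n,\qquad 1\le n\le N,\qquad \psi_0=\psi_{N+1}=0,
\]
with the potential
\begin{equation}\label{eq:V}
V_n=\sum_{1\le k\le N/2}\sigma_k\cos(\omega_kn+\phi_k),\qquad \omega_k=\frac{2\pi k}{N},\qquad \sigma_k=c_Nk^{-\alpha/2}.
\end{equation}
Here $\alpha\ge0$, the phases $\phi_k$ are independent and uniform on $[0,2\pi)$, and $c_N>0$ is chosen so that $\be[V_n^2]=\lambda^2$ for a fixed $\lambda>0$ (in \cite{ML}, $\lambda=1$). For $1<\alpha<3$, the sum \eqref{eq:V} imitates a fractional Brownian motion with Hurst parameter $(\alpha-1)/2$. The question is for which $\alpha$ the eigenvectors extend over the chain. Previous work falls into three groups.

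\smallskip\noindent\textit{(i)}
On the basis of numerical Lyapunov exponents, de Moura and Lyra predicted that all states are localized for $\alpha<2$, and that a band of extended states appears for $\alpha>2$.

\smallskip\noindent\textit{(ii)}
This prediction has been contested. Kantelhardt et al.\ \cite{KRBHW} pointed out that the normalization makes the potential locally flatter as $N$ grows. Santos Pires et al.\ \cite{SKVL} concluded from perturbation theory and numerics that the model is delocalized for all $\alpha\ge1$. The perturbative tool in this discussion is the formula of Izrailev and Krokhin \cite{IK} for the Lyapunov exponent at energy $2\cos\theta$ in a weak potential with spectral density $S$:
\begin{equation}\label{eq:IK}
\gamma\approx\frac{S(2\theta)}{8\sin^2\theta}.
\end{equation}
Applied formally to \eqref{eq:V} with $\alpha>1$, it gives a localization length of order $N^{\alpha-1}$. However, the potential \eqref{eq:V} is not weak.

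\smallskip\noindent\textit{(iii)}
The closest rigorous results concern independent potentials which decay in space \cite{DSS,KLS} or vanish with the volume \cite{KVV,RV}, and the white noise potential at high energy \cite{DL}. Localization proofs for correlated potentials, such as \cite{DK2}, rely on regular conditional distributions. These are not available here, since the law of $V$ is carried by a torus of dimension $\lfloor N/2\rfloor$ in $\R^N$. To our knowledge, neither phase of the model \eqref{eq:V} had been established.

\subsection{Main result and strategy}\label{sec:main}
Fix $\kappa\in(0,1)$, and call a site $n$ \emph{allowed} for the energy $E$ if $|E-V_n|\le2-\kappa$. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has probability $O(N^{-D})$ for every $D$.

\begin{theorem}\label{thm:main}
Let $\alpha\ge0$ and $\lambda,\ep>0$. There is a constant $C$ such that, w.o.p., every eigenpair $(E,\psi)$ of $\ch$ with $\sum_n\psi_n^2=1$ has the following properties.

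\noindent\emph{(i)} If $\alpha>2$, then $\psi_n^2\le C/N$ at every allowed site. If moreover
\begin{equation}\label{eq:window}
\max V-2+\kappa\le E\le\min V+2-\kappa,
\end{equation}
then all sites are allowed, and $\psi_n^2+\psi_{n+1}^2\ge1/(CN)$ for $1\le n<N$.

\noindent\emph{(ii)} If $1<\alpha\le2$, then $\psi_n^2\le N^{1-\alpha+\ep}$ at every allowed site.

\noindent\emph{(iii)} If $0\le\alpha<2$, then there is a site $n_\psi$ such that
\[
|\psi_n|\le10\exp\Big(-\frac{|n-n_\psi|}{N^{(\alpha-1)_++\ep}}\Big),\qquad 1\le n\le N.
\]
\end{theorem}

For $\alpha>2$ we have $\max|V|\le C_\alpha\lambda$, so the band \eqref{eq:window} is certainly nonempty for small $\lambda$. The next statement gives the phase diagram for every $\lambda$. Let $\ell(\psi)$ be the least number of sites which carry half of $\sum_n\psi_n^2$.

\begin{corollary}\label{cor}
For $\alpha\ge0$ and $\lambda,\ep>0$ there is $c>0$ such that, w.o.p., all but at most $\ep N$ eigenvectors satisfy
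\[
\begin{cases}
\ell(\psi)\le N^{\ep}&\text{if }0\le\alpha\le1,\\
N^{\alpha-1-\ep}\le\ell(\psi)\le N^{\alpha-1+\ep}&\text{if }1<\alpha\le2,\\
\ell(\psi)\ge cN&\text{if }\alpha>2.
\end{cases}
\]
The upper bounds hold without exception.
\end{corollary}

Our approach comes from the work of Song and Tindel \cite{ST} on Skorohod and Stratonovich integrals, which builds on the discrete techniques of \cite{LT}. They expand the integral of a controlled process to second order along a partition. The second order terms are split into their means, which contribute to the correction term, and a centered sum in the second chaos, which is negligible. We apply this splitting to transfer matrices. As our noise is not Gaussian, we prove the estimates we need directly.

For $\alpha>1$ we write $V=U+W$, where $U$ collects the modes whose frequency is small compared with the local wave number. The part $U$ is large, but it reflects almost nothing (Lemma~\ref{lem:wkb}). In a basis of solutions for $U$, the transfer matrix over a short interval $J$ takes the form
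\[
T_J=1+\bx^1_J+\bx^2_J+\text{remainder},
\]
where $\bx^1$ is linear and $\bx^2$ is quadratic in $W$. The pair $(\bx^1,\bx^2)$ is a discrete rough path of Brownian regularity, with $N^{\alpha-1}$ sites as its unit of time (Proposition~\ref{prop:rp}). When $\alpha>2$ the whole chain is much shorter than this unit, and the states are extended.

When $1<\alpha<2$, we replace $\bx^2$ by its mean on small cells. The resulting correction term is computed in Proposition~\ref{prop:correction}, and its real part per site is the right-hand side of \eqref{eq:IK}. Together with concentration of measure, this shows that each interval of length $N^{\alpha-1+\ep}$ is almost impenetrable, at all energies simultaneously. An algebraic argument then excludes resonances between distant intervals.

Two questions are left open. At $\alpha=2$ we find the exponent of $\ell(\psi)$, but not the limiting shape of $\psi$. We also do not study local eigenvalue statistics.

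\subsection{Notation}\label{sec:notation}
An interval $I$ is a set of consecutive integers in $\{1,\dots,N\}$. We write $|I|$ for its cardinality, $I^+$ for $I$ together with its two neighbors, and $\ch_I$ for the Dirichlet restriction of $\ch$ to $I$. A \emph{solution on $I$ at energy $E$} is a real sequence on $I^+$ with $\psi_{n+1}+\psi_{n-1}=(E-V_n)\psi_n$ for $n\in I$.

Euclidean and operator norms are denoted by $|\cdot|$. We identify $\CC$ with $\R^2$, and a complex number with the corresponding multiplication map. Positive constants $c,C$ may depend on $\alpha,\lambda,\kappa$ and on fixed exponents such as $\ep,\tau$. We write $a\asymp b$ for $cb\le a\le Cb$, and $N$ is always large. The relation $Y\prec y$ means that for every $\ep>0$ we have $|Y|\le N^\ep y$ w.o.p. All such statements are uniform in the remaining parameters, so that polynomially many of them hold simultaneously.

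\section{Preliminary material}
We gather here the probabilistic tools, the analysis of the slow part of the potential, and the estimates on discrete sums.

\subsection{Functions of the random phases}
Set $g_k=e^{i\phi_k}$ and $g=(g_k)$. We use three known results.

\smallskip\noindent\textbf{(F1)} The circle satisfies a logarithmic Sobolev inequality \cite{We}, with the following standard consequences for products \cite{Le}. For smooth $F$ we have $\Var F(g)\le\be|\nabla F(g)|^2$. If $F$ is $\Lambda$-Lipschitz, then $\Var F\le\Lambda^2$ and $\bp(|F-\be F|\ge t)\le2e^{-t^2/2\Lambda^2}$. If $Y$ is a polynomial of degree at most $2$ in $(g,\bar g)$, then $\|Y\|_{L^q}\le C_q\|Y\|_{L^2}$ for all $q$, and hence $Y\prec\|Y\|_{L^2}$.

\smallskip\noindent\textbf{(F2)} (Yurinskii's coupling \cite[Chapter 10]{Po}.) Let $y_k$ be independent centered vectors in $\R^m$, let $t>0$ and $B=mt^{-3}\sum_k\be|y_k|^3$. Then $\sum y_k$ can be coupled with a centered Gaussian vector $z$ of the same covariance so that $\bp(|\sum y_k-z|>3t)\le CB(1+|\log B|)$.

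\smallskip\noindent\textbf{(F3)} (Matrix Chernoff bound \cite{Tr}.) Let $Y_k$ be independent positive semidefinite $m\times m$ matrices with $|Y_k|\le\rho$ and $\sum\be Y_k\ge\mu\,\mathrm{Id}$. Then $\sum Y_k\ge\frac\mu2\mathrm{Id}$ with probability at least $1-me^{-\mu/8\rho}$.

\smallskip
Parseval's identity has two consequences which we use repeatedly. First, the part of $V$ made of the modes $k>k_0$ is a real-linear function of $g$ with values in $\R^N$, and
\begin{equation}\label{eq:norm}
\text{its squared operator norm is at most }N\max_{k>k_0}\sigma_k^2.
\end{equation}
Second, for a real sequence $f$ supported on $m$ sites of the chain,
\begin{equation}\label{eq:parseval}
\sum_{k_0<k\le N/2}\Big|\sum_nf_ne^{i\omega_kn}\Big|^2\ge\frac12\big(N-(2k_0+1)m\big)|f|^2 .
\end{equation}

The coupling (F2) has only polynomial accuracy. The next lemma turns it into a statement which holds with overwhelming probability.

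\begin{lemma}\label{lem:transfer}
Let $p\ge N^c$, $m\le p^3$ and $M\ge p^{20}$. For $1\le r\le M$, let $\zeta^r=\sum_ky_k^r$, where $y_k^r\in\R^m$ is a real-linear function of $g_k$. Assume the following.

\noindent\emph{(a)} The map $g\mapsto(\zeta^r)_{r\le M}$ has norm at most $p$, and $|y^r_k|\le p^{-40}$.

\noindent\emph{(b)} For each $r$ there are a closed set $\ca_r$ and a centered Gaussian vector $z^r$ such that $\bp(z^r\in\ca_r)\ge3/4$, and the covariance matrices of $z^r$ and $\zeta^r$ differ entrywise by at most $p^{-40}$.

\noindent Then w.o.p.\ there is an $r$ with $\dist(\zeta^r,\ca_r)<p^{-4}$.
\end{lemma}

\begin{proof}
We have $\sum_k\be|y_k^r|^3\le p^{-40}\be|\zeta^r|^2\le p^{-35}$, so (F2) applies with $t=p^{-6}$ and $B\le p^{-14}$. Covariance matrices satisfy $|\Sigma_1^{1/2}-\Sigma_2^{1/2}|^2\le|\Sigma_1-\Sigma_2|$. Hence the Gaussian vector given by (F2) can be coupled with $z^r$ with mean square error at most $m^2p^{-40}\le p^{-34}$. It follows that $\dist(\zeta^r,\ca_r)\le p^{-5}$ with probability at least $2/3$.

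The function $F=\sum_r\min\{\dist(\zeta^r,\ca_r),p^{-4}\}$ therefore has mean at most $Mp^{-4}/2$. It is $p\sqrt M$-Lipschitz, so (F1) gives $\bp(F=Mp^{-4})\le2\exp(-Mp^{-10}/8)$.
\end{proof}

\subsection{Regularity of the potential}
In the rest of this section $\alpha>1$, so that $c_N\asymp1$. We set $H=\frac12\min\{\alpha-1,1\}$. Given $s\in[N^{-1},1]$ and a constant $\delta\in(0,1]$ to be fixed in Lemma~\ref{lem:wkb}, define
\[
U(x)=\sum_{\omega_k\le\delta s}\sigma_k\cos(\omega_kx+\phi_k),\quad x\in\CC,\qquad\qquad W_n=V_n-U(n).
\]
The parts $U$ and $W$ are independent. We also put
\[
S_0=N^{1-\alpha}s^{-\alpha},\qquad \xi_0=s^2/S_0=N^{\alpha-1}s^{\alpha+2}.
\]
By \eqref{eq:norm}, the squared norm of $g\mapsto W$ and the norm of the covariance matrix of $W$ are at most $CS_0$.

\begin{lemma}\label{lem:reg}
We have
\begin{equation}\label{eq:holder}
V_n-V_m\prec\Big(\frac{|n-m|}N\Big)^H,\qquad W_n\prec(Ns)^{-H},\qquad \sup_\R|U'|\prec s(Ns)^{-H}.
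\end{equation}
If $\alpha<2$, $\ep>0$ and $|I|\ge N^\ep$, then w.o.p.
\begin{equation}\label{eq:osc}
\osc_IV:=\max_IV-\min_IV\ge c\,(|I|N^{-1-\ep})^H.
\end{equation}
\end{lemma}

\begin{proof}
Since $\sigma_k^2\le Ck^{-1-2H}$, the standard deviations of $V_n-V_m$, $W_n$ and $U'(x)$ are bounded by constant multiples of the right-hand sides in \eqref{eq:holder}. We conclude by (F1), using a fine grid for the supremum.

For \eqref{eq:osc}, let $b=\lfloor|I|N^{-\ep}\rfloor$ and $M=\lfloor N^\ep\rfloor-1$. Let $D\in\R^M$ consist of $M$ consecutive increments $V_{n+b}-V_n$ inside $I$. The modes $N/4b\le k\le N/2b$ give $\be|D|^2\ge cM(b/N)^{2H}$. The squared norm of $g\mapsto D$ is
\[
\sup_{|f|=1}\sum_k\sigma_k^2\,|e^{i\omega_kb}-1|^2\,\Big|\sum_{j\le M}f_je^{i\omega_kbj}\Big|^2 .
\]
Split the modes into groups of $\lfloor N/b\rfloor$ consecutive indices. In the $l$-th group we have $\sigma_k^2|e^{i\omega_kb}-1|^2\le C(b/N)^\alpha l^{-\alpha}$. The points $kb/N$ of a group are $b/N$-separated modulo $1$, so by the large sieve inequality \cite{MV} the last factor sums to at most $M+N/b\le2N/b$ over the group. The squared norm is thus at most $C(b/N)^{2H}$. By (F1), $|D|\ge c\sqrt M(b/N)^H$ w.o.p., which implies \eqref{eq:osc}.
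\end{proof}

\subsection{Solutions for the slow potential}
Fix $\tau>0$. The following condition involves the slow modes only.

\begin{hypothesis}\label{hyp:A}
The interval $I$ and the energy $E$ satisfy $|E-U(n)|\le2-s^2$ for $n\in I$. Moreover, $\sup_\R|U'|\le\eta s^3$ for some $\eta\in[N^{-1},8N^{-2\tau}]$.
\end{hypothesis}

Define $\theta_n\in(0,\pi)$ by $2\cos\theta_n=E-U(n)$, and note that $\sin\theta_n\ge s/2$. The next proof uses an iteration on shrinking complex domains, in the manner of Neishtadt \cite{Ne}.

\begin{lemma}\label{lem:wkb}
If $\delta=\delta(\tau)$ is small enough and Hypothesis~\ref{hyp:A} holds, there is a complex sequence $\vp$ on $I^+$ such that $|\vp_n|^2\le C/s$ and, for $n\in I$,
\begin{gather}
\vp_{n+1}+\vp_{n-1}=(E-U(n))\vp_n,\qquad \im(\vp_{n+1}\bar\vp_n)=1,\notag\\
\frac{\vp_{n+1}}{\vp_n}=e^{i\theta_n}+O(\eta N^\tau s),\qquad |\vp_n|^2=\frac{1+O(\eta N^\tau)}{\sin\theta_n}.\label{eq:wkb}
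\end{gather}
\end{lemma}

\begin{proof}
Let $\mathcal D\subset\CC$ be the $s^2/2$-neighborhood of $[-2+s^2,2-s^2]$. On this convex set the functions $q_\pm(w)=\frac12(w\pm i\sqrt{4-w^2})$ are holomorphic, bounded and $C_0/s$-Lipschitz, with $C_0$ absolute. They satisfy $q_+q_-=1$ and $q_++q_-=w$.

Put $y=\tau\log N/(\delta s)$ and $b=1+2C_0/s$. Let $\Omega_j$ be the complex $(y-jb)$-neighborhood of the segment $[\min I,\max I]$. The frequencies of $U$ are at most $\delta s$, so that
\[
|U'|\le e^{\delta sy}\sup_\R|U'|\le\eta N^\tau s^3\quad\text{on }\Omega_0.
\]
Hence $w_0=E-U$ maps $\Omega_0$ to within $o(s^2)$ of $[-2+s^2,2-s^2]$. Define on $\Omega_{j+1}$
\[
w_{j+1}(x)=w_0(x)+q_-(w_j(x))-q_-(w_j(x-1)).
\]
Then $|w_1-w_0|\le C_0\eta N^\tau s^2$. For $f$ holomorphic on $\Omega_j$, Cauchy's estimate gives $|f(x)-f(x-1)|\le\sup_{\Omega_j}|f|/(b-1)$ on $\Omega_{j+1}$. By induction, all $w_j$ take values in $\mathcal D$ and
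\[
\sup_{\Omega_{j+1}}|w_{j+1}-w_j|\le2^{-j}C_0\eta N^\tau s^2 .
\]
Take $j=\lceil10\log_2N\rceil$, and choose $\delta$ so small that $(j+3)b\le y$. The numbers $m_n=q_+(w_j(n))$ satisfy $\im m_n\ge cs$ on $I^+$, and for $n\in I$,
\[
m_n=e^{i\theta_n}+O(\eta N^\tau s),\qquad m_n=E-U(n)-1/m_{n-1}+O(N^{-10}).
\]

Let $\tilde m$ solve this recursion without the error term, with the same value as $m$ at $\min I-1$. The maps $z\mapsto E-U(n)-1/z$ are isometries of the hyperbolic half plane. Each step thus adds at most $CN^{-10}/s$ to the hyperbolic distance between $m_n$ and $\tilde m_n$, whence $\tilde m_n=m_n+O(N^{-8})$. Define $\vp$ by $\vp_{n+1}=\tilde m_n\vp_n$, and normalize the constant Wronskian $\im(\vp_{n+1}\bar\vp_n)=|\vp_n|^2\im\tilde m_n$ to be $1$.
\end{proof}

\subsection{A discrete rough path above the fast potential}
In this subsection and the next we condition on the slow modes and assume Hypothesis~\ref{hyp:A}. In particular, $\vp$ is deterministic.

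Let $\psi$ be a solution on $I$ at an energy $E'$. Its \emph{amplitude} is
\begin{equation}\label{eq:amp}
a_n=\frac{\psi_n\bar\vp_{n-1}-\psi_{n-1}\bar\vp_n}{2i},\qquad\text{so that}\qquad\psi_n=2\re(a_n\vp_n).
\end{equation}
The equations for $\psi$ and $\vp$ give
\[
a_{n+1}=\big(1+(W_n+E-E')A_n\big)a_n,\qquad A_na=\frac i2\big(|\vp_n|^2a+\bar\vp_n^{\,2}\,\bar a\big).
\]
The real-linear maps $A_n$ satisfy $|A_n|\le C/s$ and $A_n^2=0$. For an interval $J\subset I$, let $T_J(E')$ be the map $a_{\min J}\mapsto a_{\max J+1}$. It has determinant $1$. We set
\[
\bx^1_J=\sum_{n\in J}W_nA_n,\qquad \bx^2_J=\sum_{m,n\in J,\ m<n}W_nW_mA_nA_m .
\]
Estimate \eqref{eq:chaos} below is the counterpart of the second chaos bound in \cite[Section 2.5]{ST}.

\begin{proposition}\label{prop:rp}
Let $J\subset I$, and let $J_1,\dots,J_r\subset I$ be disjoint intervals of length at most $b$. Then
\begin{gather}
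\bx^1_J\prec(|J|/\xi_0)^{1/2},\qquad \bx^2_J\prec|J|/\xi_0,\label{eq:rp}\\
\sum_{l\le r}\big(\bx^2_{J_l}-\be[\bx^2_{J_l}]\big)\prec r^{1/2}\,b/\xi_0.\label{eq:chaos}
\end{gather}
If $|J|\le N^{-\ep}\xi_0$ for a fixed $\ep>0$, then
\begin{equation}\label{eq:davie}
\sup_{|E'-E|\le N^{-10\alpha}}\big|T_J(E')-1-\bx^1_J-\bx^2_J\big|\prec(|J|/\xi_0)^{3/2}.
\end{equation}
\end{proposition}

\begin{proof}
\noindent\textbf{Step 1:} Moment bounds. We have $\be|\bx^1_J|^2\le CS_0s^{-2}|J|$. For a real matrix $B$, the Poincar\'e inequality in (F1) yields
\[
\Var\langle W,BW\rangle\le CS_0\,\be|(B+B^T)W|^2\le CS_0^2\|B\|_{\rm HS}^2 .
\]
Each entry of $\sum_l\bx^2_{J_l}$ is such a quadratic form, with $\|B\|_{\rm HS}^2\le Crb^2s^{-4}$. This gives \eqref{eq:chaos}.

Let $R(n-m)=\be[W_nW_m]$, that is, $R(n)=\frac12\sum_{\omega_k>\delta s}\sigma_k^2\cos(\omega_kn)$. Since $\sigma_k$ decreases, Abel summation gives $|R(n)|\le CS_0/(1+\dist(n,N\Z))$. Thus $|\be[\bx^2_J]|\le C|J|\log N/\xi_0$, and \eqref{eq:rp} follows.

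\smallskip\noindent\textbf{Step 2:} The remainder. We follow Davie's argument \cite{Da}. Replacing $W_n$ by $W_n+E-E'$ changes $\bx^1$ and $\bx^2$ by at most $N^{5-10\alpha}\le\xi_0^{-2}$, so we may work with the modified sums. Let $0<\ep'<\ep/2$ and $u_J=N^{\ep'}(|J|/\xi_0)^{1/2}\le1/100$. W.o.p.\ we have $|\bx^1_J|\le u_J$ and $|\bx^2_J|\le u_J^2$ for all intervals and energies under consideration.

We show by induction on $|J|$ that $\mathcal R_J=T_J-1-\bx^1_J-\bx^2_J$ satisfies $|\mathcal R_J|\le30u_J^3$. It vanishes for $|J|\le2$. Otherwise, split $J$ into a left part $J'$ and a right part $J''$ of lengths at most $2|J|/3$. From $T_J=T_{J''}T_{J'}$ we get
\begin{multline*}
\mathcal R_J=\mathcal R_{J'}+\mathcal R_{J''}+\bx^1_{J''}\bx^2_{J'}+\bx^2_{J''}\bx^1_{J'}+\bx^2_{J''}\bx^2_{J'}\\
+\mathcal R_{J''}(T_{J'}-1)+(\bx^1_{J''}+\bx^2_{J''})\mathcal R_{J'}.
\end{multline*}
Hence $|\mathcal R_J|\le(30\sqrt{2/3}+3+150u_J)u_J^3\le30u_J^3$. As $\ep'$ is arbitrary, \eqref{eq:davie} follows.
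\end{proof}

\subsection{The correction term}
Assume now $1<\alpha<2$ and $\tau\le\min\{H^2/3,\,2-\alpha\}$. We compute $\be[\bx^2_J]$ on intervals where the wave number is close to a constant $\theta\in(0,\pi)$. Put
\begin{gather*}
s=\tfrac12\sin\theta,\qquad d=|\sin2\theta|,\\
\Delta=\dist(2\cos\theta,\{-2,0,2\}),\qquad \Delta_0=N^{-H(1-2H)}.
\end{gather*}
Then $\Delta\asymp sd$, $\Delta\le8s^2$, $d\le4s$ and $|2\cos\theta|\le2-4s^2$. We allow $\theta$ to come polynomially close to the edges and to the center of the band.

\begin{hypothesis}\label{hyp:B}
The triple $(I,E,\theta)$ satisfies $\Delta\ge\Delta_0$, and
\[
|E-U(n)-2\cos\theta|\le N^{-\tau}\Delta\quad\text{for }n\in I,\qquad \sup_\R|U'|\le N^{-2\tau}s\Delta .
\]
\end{hypothesis}

This implies Hypothesis~\ref{hyp:A} with $\eta=N^{-2\tau}\Delta/s^2$, and \eqref{eq:wkb} becomes
\begin{equation}\label{eq:plane}
\frac{\vp_{n+1}}{\vp_n}=e^{i\theta}+O(dN^{-\tau}),\qquad|\vp_n|^2=\frac{1+O(N^{-\tau})}{\sin\theta}.
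\end{equation}
The condition $\Delta\ge\Delta_0$ alone gives
\begin{equation}\label{eq:room}
(Ns)^{-H}\le CN^{-H}\Delta_0^{-1-H/2}\,\Delta\le CN^{-H^2}\Delta .
\end{equation}

Let $S$ be the even $2\pi$-periodic function which vanishes on $[0,\delta s]$ and equals $\frac N4c_N^2(N\omega/2\pi)^{-\alpha}$ on $(\delta s,\pi]$. Define
\[
\xi=\frac{4\sin^2\theta}{S(2\theta)} .
\]
Since $4s\le\dist(2\theta,2\pi\Z)\le2\pi s$, we have $\xi\asymp\xi_0=(Ns)^{2H}s^3$. By \eqref{eq:room}, $\xi\ge cN^{2H^2}s/d^2$. Therefore
\begin{equation}\label{eq:xi}
d\,\xi\ge N^\tau,\qquad \xi\le CN^{\alpha-1}\le CN^{1-\tau}.
\end{equation}
Finally, write $\bx^1_Ja=iv_Ja+\zeta_J\bar a$, where $v_J=\frac12\sum_JW_n|\vp_n|^2$ and $\zeta_J=\frac i2\sum_JW_n\bar\vp_n^{\,2}$.

\begin{proposition}\label{prop:correction}
Assume Hypothesis~\ref{hyp:B}. There is a real number $\beta$ with $|\beta|\le C$ such that the following holds. Let $J,J'$ be equal or disjoint intervals, contained in a subinterval of $I$ of length at most $\xi\log^4N$. Then, up to errors $O(N^{-\tau/2})$,
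\[
\be[\bx^2_J]=\Big(\frac12+i\beta\Big)\frac{|J|}\xi,\qquad
\be[\zeta_J\bar\zeta_{J'}]=\frac{|J\cap J'|}{\xi},\qquad
\be[\zeta_J\zeta_{J'}]=\be[v_J^2]=0 .
\]
\end{proposition}

\begin{proof}
\noindent\textbf{Step 1:} The covariance. For $|n|\le N/2$ and $0\le a<b\le\pi$, summing a geometric series shows that $\frac{2\pi}N\sum_{a<\omega_k\le b}e^{i\omega_kn}=\int_a^be^{i\omega n}\dd\omega+O(1/N)$. As $S$ decreases on $(\delta s,\pi]$, it follows that
\[
R(n)=\tilde R(n)+O(S_0/N),\qquad \tilde R(n)=\frac1\pi\int_0^\pi S(\omega)\cos(\omega n)\,\dd\omega .
\]
Replacing $R$ by $\tilde R$ changes each expectation in the statement by $O(\xi N^{-1}\log^8N)$, which is acceptable by \eqref{eq:xi}. We have $|\tilde R(n)|\le CS_0s$, and integration by parts gives
\[
\tilde R(n)=-\frac{S(\delta s+)\sin(\delta sn)}{\pi n}+O\Big(\frac{S_0}{sn^2}\Big),\qquad n\ge1.
\]

Let $R_+(0)=\tilde R(0)/2$ and $R_+(n)=\tilde R(n)$ for $n\ge1$. Each $\nu\in\{0,\pm2\theta\}$ is at distance at least $\delta s$ from $\pm\delta s+2\pi\Z$. Abel summation thus yields
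\begin{equation}\label{eq:tail}
r_\nu(j):=\sum_{n\ge j}R_+(n)e^{-i\nu n}=O\Big(\frac{S_0}{1+sj}\Big),\qquad j\ge0.
\end{equation}
Put $\mu(\nu)=r_\nu(0)$. By Fourier inversion $2\re\mu(\nu)=S(\nu)$, and in particular $\mu(0)=0$. We take $\beta=\im\mu(2\theta)/S(2\theta)$.

\smallskip\noindent\textbf{Step 2:} Ordered sums. Let $f,h$ be among the sequences $\vp^2,\bar\vp^{\,2},|\vp|^2$. By \eqref{eq:plane}, $h_{n+1}/h_n=e^{i\nu}+O(dN^{-\tau})$, with $\nu=2\theta,-2\theta,0$ respectively. Let $J$ have length at most $\xi\log^4N$ and left end point $m_0$. Summation by parts and \eqref{eq:tail} give
\[
\sum_{m=m_0}^nR_+(n-m)h_m=\mu(\nu)h_n+\frac{S_0}s\,O\Big(\frac1{1+s(n-m_0)}+N^{-\tau}\log N\Big).
\]
We multiply by $f_n$ and sum over $n\in J$. If $f=\bar h$, then $f_nh_n=(1+O(N^{-\tau}))/\sin^2\theta$. Otherwise, consecutive terms of $fh$ have ratio $e^{i\nu'}+O(dN^{-\tau})$ with $\nu'\in\{\pm2\theta,\pm4\theta\}$. Since $|e^{i\nu'}-1|\ge d$, telescoping gives $|\sum_Jf_nh_n|\le Cs^{-2}(d^{-1}+N^{-\tau}|J|)$. In view of \eqref{eq:xi}, we obtain
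\begin{equation}\label{eq:ordered}
\Sigma_J:=\sum_{m,n\in J,\ m\le n}R_+(n-m)f_nh_m=\frac{\mu(\nu)|J|}{\sin^2\theta}\,\1_{\{f=\bar h\}}+O(N^{-\tau/2}).
\end{equation}

\smallskip\noindent\textbf{Step 3:} Conclusion. The covariances with $J=J'$ follow at once from \eqref{eq:ordered}. If $J'$, $G$, $J$ are consecutive intervals, with $G$ possibly empty, the sum over $m\in J'$ and $n\in J$ equals $\Sigma_{J'\cup G\cup J}-\Sigma_{J'\cup G}-\Sigma_{G\cup J}+\Sigma_G$, and the main terms cancel. Finally, since $A_n^2=0$, we may add the diagonal terms with weight $1/2$ to $\bx^2_J$. We have
\[
4A_nA_ma=\big(\bar\vp_n^{\,2}\vp_m^2-|\vp_n|^2|\vp_m|^2\big)a+\big(\bar\vp_n^{\,2}|\vp_m|^2-|\vp_n|^2\bar\vp_m^{\,2}\big)\bar a .
\]
By \eqref{eq:ordered} and $\mu(0)=0$, only the first of the four terms contributes. It gives $\mu(2\theta)|J|/(4\sin^2\theta)=(\frac12+i\beta)|J|/\xi$.
\end{proof}

\section{Extension of the states in the case $\alpha>1$}
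Below the length $N^{\alpha-1}$, solutions have a semiclassical form. For $\alpha>2$ and small $\ep$, the length restriction in the next theorem is void.

\begin{theorem}\label{thm:ext}
Let $\alpha>1$ and $\ep>0$. There is $c>0$ such that w.o.p.\ the following holds for every $E\in\R$ and every interval $I$ of allowed sites with $|I|\le N^{\alpha-1-\ep}$. Each solution on $I$ at energy $E$ can be written as
\[
\psi_n=\frac{A}{\sqrt{\sin\vartheta_n}}\big(\cos\Theta_n+O(N^{-c})\big),\qquad \Theta_{n+1}-\Theta_n=\vartheta_n+O(N^{-c}),\qquad n\in I,
\]
where $A\ge0$ and $\vartheta_n=\arccos((E-V_n)/2)$.
\end{theorem}

\begin{proof}
Take $s=\sqrt{\kappa/2}$, $\tau=H/3$ and $\eta=N^{-2\tau}$, so that $\xi_0\asymp N^{\alpha-1}$. Consider the polynomially many pairs $(I,E_0)$ with $E_0\in N^{-10\alpha}\Z\cap[-N,N]$. Since Hypothesis~\ref{hyp:A} depends only on the slow modes, Proposition~\ref{prop:rp} and a union bound show that w.o.p.\ the estimates \eqref{eq:rp} and \eqref{eq:davie} hold for all pairs which satisfy it.

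Let $E,I$ be as in the statement and let $E_0$ be the grid point nearest to $E$. By \eqref{eq:holder}, $(I,E_0)$ satisfies Hypothesis~\ref{hyp:A}, and $\theta_n-\vartheta_n=O(N^{-H/2})$. Hence $T_J(E)=1+O(N^{-\ep/3})$ for all $J\subset I$. With $a=a_{\min I}$ this gives $a_n=a+O(N^{-\ep/3}|a|)$. The claim follows from \eqref{eq:wkb} and \eqref{eq:amp}, with $A=2|a|$ and $\Theta_n=\arg(a\vp_n)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} (i) and (ii)]
We have $\cos^2\Theta+\cos^2(\Theta+\vartheta)\ge1-|\cos\vartheta|$. Thus, in the setting of Theorem~\ref{thm:ext},
\begin{equation}\label{eq:flat}
\psi_n^2+\psi_{n+1}^2\asymp A^2\qquad\text{whenever }n,n+1\in I.
\end{equation}
A normalized eigenvector therefore satisfies $\max_I\psi_n^2\le C/|I|$. We use this with $\kappa/2$ in place of $\kappa$.

If $1<\alpha\le2$, then by \eqref{eq:holder} each site lies in an interval of length $\lfloor N^{\alpha-1-\ep/2}\rfloor$ on which $\osc V\le\kappa/2$ (we may assume $\ep<\alpha-1$). This proves (ii). If $\alpha>2$, then $\sum k^{-\alpha/2}<\infty$ and $|V_n-V_m|\le C\sum_kk^{-\alpha/2}\min\{1,k|n-m|/N\}$. Hence $\osc V\le\kappa/2$ on all intervals of length at most $cN$, which gives the upper bound in (i). Under \eqref{eq:window}, we apply \eqref{eq:flat} to the whole chain.
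\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
The upper bound is trivial for $\alpha=2$. For $\alpha<2$ it follows from Theorem~\ref{thm:main} (iii), which is proved independently below.

For the lower bounds, let $\nu_n$ be the spectral measure of $\ch-V_n$ at the site $n$. Its $j$-th moment is a polynomial in the differences $V_m-V_n$ with $|m-n|\le j$. By \eqref{eq:holder}, w.o.p.\ these moments converge to those of the arcsine law on $[-2,2]$, uniformly in $\sqrt N\le n\le N-\sqrt N$. Consequently
\[
\sum_{(E,\psi)}\ \sum_{n\text{ not allowed}}\psi_n^2=\sum_n\nu_n\big(\{|x|>2-\kappa\}\big)\le(\sqrt\kappa+o(1))N.
\]
So at most $5\sqrt\kappa N$ eigenvectors have more than a quarter of their mass outside the allowed sites. For the others, any set carrying half of the mass carries a quarter of it on allowed sites. Choose $5\sqrt\kappa\le\ep$ and apply Theorem~\ref{thm:main} (i) or (ii).
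\end{proof}

\section{Localization in the case $0\le\alpha<2$}
Fix $\ep>0$ with $(\alpha-1)_++\ep<1$. In this section we set
\[
L=\lceil N^{(\alpha-1)_++\ep}\rceil,\qquad \varrho=\exp(-\tfrac12\log^2N).
\]

\begin{definition}
An interval $I$ is a barrier at energy $E$ if there is $n\in I$ such that every solution on $I$ at energy $E$ satisfies $|\psi_n|\le\varrho^2\max_{I^+}|\psi|$.
\end{definition}

An interval containing a barrier is itself a barrier. Localization rests on the next two statements, whose proofs are postponed.

\begin{proposition}\label{prop:barrier}
W.o.p., every interval of length $L$ is a barrier at every real energy.
\end{proposition}

\begin{lemma}\label{lem:sep}
W.o.p., $\dist(\spec\ch_I,\spec\ch_J)>\varrho$ for all disjoint intervals $I,J$ of length at most $2L+1$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main} (iii)]
We use the two-box argument of von Dreifus and Klein \cite{DK1}. Let $(E,\psi)$ be a normalized eigenpair and $x$ a site. Let $n_-$ and $n_+$ be the sites provided by the barriers $[x-L,x-1]$ and $[x+1,x+L]$. If one of these intervals leaves the chain, use $n_-=0$ or $n_+=N+1$ instead. On $I_x=[n_-+1,n_+-1]$, the vector $(\ch_{I_x}-E)\psi$ has norm at most $|\psi_{n_-}|+|\psi_{n_+}|$. So if $\dist(E,\spec\ch_{I_x})\ge\varrho/2$, then
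\begin{equation}\label{eq:step}
|\psi_x|\le4\varrho\max_{|y-x|\le L+1}|\psi_y|\le e^{-1}\max_{|y-x|\le L+1}|\psi_y|.
\end{equation}
This fails at a point $n_\psi$ where $|\psi|$ is maximal, so $E$ is within $\varrho/2$ of the spectrum of $\ch_{I_{n_\psi}}$. By Lemma~\ref{lem:sep}, \eqref{eq:step} then holds whenever $|x-n_\psi|>2L$. Iterating, we get $|\psi_x|\le e^2\exp(-|x-n_\psi|/(L+1))$. Since $\ep$ is arbitrarily small, this is our claim.
\end{proof}

We now construct barriers, starting with the place where the correction term enters.

\begin{lemma}\label{lem:run}
Let $1<\alpha<2$ and $\tau\le\min\{H^2/3,\ep\}$. Condition on the slow modes, and assume Hypothesis~\ref{hyp:B} with $|I|\ge N^{\alpha-1+\ep/3}$. Then w.o.p.\ $I$ is a barrier at every energy $E'$ with $|E'-E|\le N^{-10\alpha}$.
\end{lemma}

\begin{proof}
Let $p=\lfloor N^{\tau/100}\rfloor$, $K=\lceil\sqrt{\log N}\rceil$ and $Q=\lceil\log^3N\rceil$. We group consecutive sites as follows. A \emph{cell} has $\lfloor\xi/p^2\rfloor$ sites, a \emph{block} has $p$ cells, a \emph{segment} has $Kp$ blocks, and a \emph{run} has $2Q$ segments. Thus a run has $m=2QKp^2\le p^3/2$ cells and at most $\xi\log^4N$ sites. By \eqref{eq:xi}, $I$ contains $M\ge N^{\ep/4}\ge p^{20}$ disjoint runs.

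\smallskip\noindent\textbf{Step 1:} Replacing $\bx^2$ by its mean. Let $Z(w)$ denote the map $a\mapsto w\bar a$. For $z\in\CC^m$ indexed by the cells of a run, and for a block $b$ of this run, set
\[
P_b(z)=1+\sum_{j\in b}Z(z_j)+\sum_{j,l\in b,\ j<l}Z(z_l)Z(z_j)+\frac1p\Big(\frac12+i\beta\Big).
\]
Let $\zeta\in\CC^m$ consist of the variables $\zeta_J$ attached to the cells. Chen's relation reads
\[
\bx^2_b=\sum_{j,l\in b,\ j<l}\bx^1_l\bx^1_j+\sum_{j\in b}\be[\bx^2_j]+\sum_{j\in b}\big(\bx^2_j-\be[\bx^2_j]\big).
\]
The last sum is $\prec p^{-3/2}$ by \eqref{eq:chaos}. By Proposition~\ref{prop:correction}, the middle sum is $(\frac12+i\beta)/p+O(p^{-49})$, and $\bx^1_j-Z(\zeta_j)\prec p^{-25}$. Together with \eqref{eq:davie}, this shows that w.o.p., for all blocks of all runs and all $E'$,
\begin{equation}\label{eq:TP}
|T_b(E')-P_b(\zeta)|\le p^{-4/3}.
\end{equation}

\smallskip\noindent\textbf{Step 2:} A Brownian model. Let $B$ be a complex Brownian motion with $\be|B_t|^2=t$, and consider the It\^o equation
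\begin{equation}\label{eq:sde}
\dd a_t=\bar a_t\,\dd B_t+(\tfrac12+i\beta)a_t\,\dd t .
\end{equation}
Its Stratonovich form is $\dd a=\bar a\circ\dd B+i\beta a\,\dd t$, so its flow has determinant $1$. By It\^o's formula, $\log|a_t|$ is a Brownian motion with drift $1/2$ and variance $t/2$. Give each cell the duration $p^{-2}$. Let $z\in\CC^m$ consist of the increments of $B$ over the cells, and let $\Phi_b$ be the flow over the block $b$. We claim that with probability tending to $1$:

\smallskip
\noindent(A) $\max_j|z_j|\le1$, and $|\Phi_b-P_b(z)|\le p^{-4/3}$ for all $b$.

\noindent(B) Every product of at most $Kp$ consecutive maps $\Phi_b$ has norm at most $p^{1/20}$.

\noindent(C) If $\Phi_-,\Phi_+$ are the products over two consecutive segments, then
\[
\max\{|\Phi_-^{-1}a|,|\Phi_+a|\}\ge3|a|\qquad\text{for all }a\in\CC.
\]

For (A), the second order It\^o--Taylor expansion over a time $1/p$ has a remainder $O(p^{-3/2})$ in every $L^q$. The iterated integral in it differs from its left Riemann sum of step $p^{-2}$ by $O(p^{-3/2})$ as well. For (B), the law of $\log|a_t|$ bounds the probability of failure for one product by $C\exp(-c\log^2N/K)$.

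For (C), both $|\Phi_+|$ and $|\Phi_-^{-1}|=|\Phi_-|$ exceed $e^{K/4}$, except with probability $Ce^{-K/16}$. The map $\Phi_+$ is independent of $\Phi_-$, and its law is invariant under conjugation by rotations. Hence the lines most contracted by $\Phi_+$ and by $\Phi_-^{-1}$ form an angle at least $e^{-K/8}$, except with probability $Ce^{-K/8}$. Every $a$ then forms an angle at least $e^{-K/8}/2$ with one of these lines, so the maximum in (C) is at least $ce^{K/8}|a|$. Since $Qe^{-K/16}\to0$, the claim is proved.

\smallskip\noindent\textbf{Step 3:} Some run is close to the model. Let $\ca$ be the closure of the set of $z\in\CC^m$ for which there exist maps $\Phi_b$ of determinant $1$ satisfying (A), (B) and (C). We apply Lemma~\ref{lem:transfer} to the vectors $\zeta$ of the $M$ runs, with $\ca_r=\ca$. Assumption (b) follows from Step 2 and Proposition~\ref{prop:correction}.

For (a), the Cauchy--Schwarz inequality in each cell and \eqref{eq:norm} bound the squared operator norm by $C\xi p^{-2}s^{-2}S_0\le C$. A fast mode has $\sigma_k^2\le CS_0/N$, so its contribution to one run has norm at most
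\[
C\sqrt m\,\sigma_k\,\xi p^{-2}s^{-1}\le C(\xi/N)^{1/2}\le p^{-40}.
\]
We conclude that w.o.p.\ some run satisfies $\dist(\zeta,\ca)<p^{-4}$.

\smallskip\noindent\textbf{Step 4:} Conclusion. For this run, choose $z$ with $|z-\zeta|<p^{-4}$ and maps $\Phi_b$ satisfying (A), (B), (C). Then $|P_b(z)-P_b(\zeta)|\le Cp^{-2}$, so \eqref{eq:TP} gives $|T_b(E')-\Phi_b|\le3p^{-4/3}$. Expand the product of the $T_b(E')$ over a segment in these differences. By (B), it differs from the product of the $\Phi_b$ by at most
\[
p^{1/20}\Big(\big(1+3p^{1/20-4/3}\big)^{Kp}-1\Big)=o(1).
\]
The same holds for the inverses, since inversion of $2\times2$ matrices of determinant $1$ preserves distances.

By (C), the amplitudes $a^{(0)},\dots,a^{(2Q)}$ of any solution at the ends of the segments therefore satisfy $\max\{|a^{(j-1)}|,|a^{(j+1)}|\}\ge2|a^{(j)}|$ for $0<j<2Q$. Hence $|a^{(Q)}|\le2^{-Q}\max_j|a^{(j)}|$. By \eqref{eq:amp} and $|\vp_n|^2\le CN$, the middle site of the run satisfies $|\psi_n|\le CN2^{-Q}\max_{I^+}|\psi|$, and $I$ is a barrier.
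\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:barrier}]
Suppose first that $|E-V_n|\ge2+u$ on an interval $J$, with $0<u\le1$. Then $|\psi_{n+1}|+|\psi_{n-1}|\ge(2+u)|\psi_n|$ on $J$. Comparison with a hyperbolic cosine shows that at the middle of $J$,
\begin{equation}\label{eq:forbidden}
|\psi_n|\le2e^{-c\sqrt u\,|J|}\max_{J^+}|\psi|.
\end{equation}

\noindent\textit{Case 1: $1<\alpha<2$.}
Let $\tau=\min\{H^2/3,\ep H/7\}$. Consider the polynomially many triples $(I',E_0,\theta)$ with $|I'|=\lceil N^{\alpha-1+\ep/3}\rceil$, $E_0,\theta\in N^{-10\alpha}\Z$, $|E_0|\le N$ and $\Delta\ge\Delta_0$. W.o.p., the bounds \eqref{eq:holder} hold for all the corresponding values of $s$, and the conclusion of Lemma~\ref{lem:run} holds for every triple satisfying Hypothesis~\ref{hyp:B}. By Lemma~\ref{lem:reg} we may also assume that
\[
\osc_IV\ge cN^{3\ep H/4}\Delta_0,\qquad \osc_{I'}V\le N^{\ep H/2}\Delta_0
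\]
for all $I$ of length $L$ and all $I'$ as above.

Let $E\in\R$ and $|I|=L$. Put $\Delta_1=N^{2\ep H/3}\Delta_0=o(1)$. There is a site $n_*\in I$ with
\[
\dist(E-V_{n_*},\{-2,0,2\})\ge\Delta_1 .
\]
Otherwise, since the increments of $V$ are $o(1)$, all values $E-V_n$ on $I$ would be close to the same point, and $\osc_IV\le2\Delta_1$. Choose $I'\subset I$ containing $n_*$, and note that $\osc_{I'}V\le N^{-\ep H/6}\Delta_1$.

If $|E-V_{n_*}|>2$, then \eqref{eq:forbidden} applies to $I'$ with $u=\Delta_0$. As $\sqrt{\Delta_0}\,|I'|\ge N^H$, the interval $I'$ is a barrier. If $|E-V_{n_*}|<2$, let $E_0$ and $\theta$ be the grid points nearest to $E$ and to $\arccos((E-V_{n_*})/2)$. Then $\Delta\ge\Delta_1/2$. By \eqref{eq:holder} and \eqref{eq:room}, we have $\max|W_n|\le N^{-2\tau}\Delta$ and $\sup_\R|U'|\le N^{-2\tau}s\Delta$. Thus $(I',E_0,\theta)$ satisfies Hypothesis~\ref{hyp:B}, and $I'$ is again a barrier at $E$.

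\smallskip\noindent\textit{Case 2: $0\le\alpha\le1$.}
Here $c/\log N\le N\sigma_k^2\le CN/k$. Let $p=\lfloor N^{\ep/100}\rfloor$, $t=p^{1/10}$ and $m=\lceil\log^4N\rceil$. We now let $U$ consist of the modes $k\le N/p$, and set $W=V-U$. W.o.p.\ $|U|$ and $|V|$ are at most $t/20$ on the chain. By \eqref{eq:forbidden} it suffices to treat $|E|\le t/10$. We fix such an $E$ in a grid of mesh $N^{-1}$, fix $I$ of length $L$, and condition on $U$.

The interval $I$ contains at least $p^{20}$ disjoint windows of length $m$. The restrictions of $W$ to these windows satisfy assumption (a) of Lemma~\ref{lem:transfer}. Consider one window, labeled $\{1,\dots,m\}$. Let $z$ be a centered Gaussian vector with the covariance of $W$ there, and let $G$ be the Green function of the window at energy $E$ for the potential $U+z$. We claim that with probability tending to $1$,
\begin{equation}\label{eq:green}
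|G(x,y)|\le p\,e^{-\gamma|x-y|}\quad\text{for all }x,y,\qquad \gamma=c/\log N.
\end{equation}

We use the method of \cite{KS,DSS,SVW}. By \eqref{eq:parseval}, the covariance of $z$ is at least $\varsigma^2\mathrm{Id}$ with $\varsigma^2=c/\log N$. Hence $E-U-z=b+\varsigma\chi$, where $\chi$ is a standard Gaussian vector independent of $b$. We condition on $b$, and may assume $|b_n|\le t/2$. Put $\rho_1=b_1+\varsigma\chi_1$ and $\rho_n=b_n+\varsigma\chi_n-1/\rho_{n-1}$. Then
\[
G(x,y)=G(y,y)\,(\rho_x\cdots\rho_{y-1})^{-1},\qquad x<y.
\]
The variables $\rho_n$ and $1/G(n,n)$ have densities bounded by $1/\varsigma$. So, with probability tending to $1$, all $|\rho_n|$ and $|G(n,n)|$ are at most $t$.

On $L^2(\R)$, let $\mathcal C$ be the convolution with the law of $\varsigma\chi_1$, and let $\mathcal Uf(\rho)=|\rho|^{-1}f(-1/\rho)$, which is unitary. Set $\mathcal T_nf=\mathcal U\mathcal C[f(b_n+\cdot)]$. The Markov property gives
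\begin{equation}\label{eq:KS}
\be\Big[\frac{\1_{\{|\rho_x|\le t,\,|\rho_y|\le t\}}}{|\rho_x\cdots\rho_{y-1}|}\Big]\le\frac{2t}\varsigma\,\|\mathcal T_{x+1}\cdots\mathcal T_y\| .
\end{equation}
To bound this norm, write $f^\sharp$ for the part of $f$ with frequencies outside $[-\frac1{10},\frac1{10}]$. Then
\[
\|f\|^2-\|\mathcal Cf\|^2\ge c\varsigma^2\|f^\sharp\|^2,\qquad \|f\|_{L^2[-1,1]}\le0.3\|f\|+\|f^\sharp\|.
\]
Let $h=\mathcal Cf$. Since $\mathcal U$ exchanges $[-1,1]$ with its complement, one of $h$ and $\mathcal Uh$ has at least half of its squared norm in $[-1,1]$. So either $\|f^\sharp\|\ge\|h^\sharp\|\ge0.4\|h\|$, or $\|(\mathcal Uh)^\sharp\|\ge0.4\|h\|$. In both cases $\|\mathcal C\mathcal U\mathcal Cf\|\le(1-c\varsigma^2)\|f\|$. Translations commute with $\mathcal C$, so the norm in \eqref{eq:KS} is at most $2e^{-\gamma(y-x)}$. Markov's inequality at level $t^3e^{-\gamma(y-x)}$ and a union bound prove \eqref{eq:green}.

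By Lemma~\ref{lem:transfer}, w.o.p.\ on some window $W$ is within $p^{-4}$ of a vector $z$ satisfying \eqref{eq:green}. By the Neumann series, the Green function of $V$ on this window satisfies \eqref{eq:green} with $2p$ in place of $p$, at all energies within $N^{-1}$ of $E$. Any solution at such an energy is then bounded at the middle of the window by $4pe^{-c\log^3N}\max_{I^+}|\psi|$. A union bound over $I$ and $E$ ends the proof.
\end{proof}

It remains to separate the spectra. The usual Wegner argument raises the potential on one interval only, which the constraint \eqref{eq:V} does not permit. We rotate a single phase instead.

\begin{proof}[Proof of Lemma~\ref{lem:sep}]
Fix $I,J$ and let $\Lambda=I\cup J$. Let $e_k\in\R^\Lambda$ have entries $\sin(\omega_kn+\phi_k)$. Then $|e_k|^2\le|\Lambda|\le N^{1-c}$, and $\sum_k\be[e_ke_k^T]\ge\frac N8\mathrm{Id}$ by \eqref{eq:parseval}. By (F3), w.o.p.
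\begin{equation}\label{eq:frame}
\sum_k\langle e_k,f\rangle^2\ge\frac N{16}|f|^2\qquad\text{for all }f\in\R^\Lambda .
\end{equation}

The eigenvalues of $\ch_I$ and $\ch_J$ are simple, hence smooth in the phases. Let $F$ be the $j$-th eigenvalue of $\ch_I$ minus the $l$-th eigenvalue of $\ch_J$, with normalized eigenvectors $\psi$ and $\tilde\psi$. Then $\partial F/\partial\phi_k=-\sigma_k\langle e_k,f\rangle$, where $f_n=\psi_n^2-\tilde\psi_n^2$. The two supports are disjoint, so $|f|^2\ge1/N$. Under \eqref{eq:frame}, there is thus a $k$ with $|\partial F/\partial\phi_k|\ge N^{-C}$.

Fix $k$ and all the other phases. For $y\in\R$, the function
\[
\phi_k\longmapsto\det(\ch_I\otimes\mathrm{Id}-\mathrm{Id}\otimes\ch_J-y)
\]
is a trigonometric polynomial of degree at most $N^2$ which vanishes wherever $F=y$. It is identically zero for only finitely many $y$. For every other $y$, the equation $F=y$ has at most $2N^2$ solutions $\phi_k$. The area formula gives
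\[
\int_0^{2\pi}\1_{\{|F|\le\varrho\}}\Big|\frac{\partial F}{\partial\phi_k}\Big|\,\dd\phi_k\le4N^2\varrho .
\]
Therefore $\bp(|F|\le\varrho,\ |\partial F/\partial\phi_k|\ge N^{-C})\le N^{C+2}\varrho$. We conclude by summing over $k,j,l,I,J$.
\end{proof}

Our results explain how the two conclusions recalled in Section~\ref{sec:background} fit together.

\begin{remark}[A comparison with \cite{ML}]
Theorem~\ref{thm:main} confirms the threshold $\alpha=2$. Above it, all states in the band \eqref{eq:window} fill the chain. Below it, every state is localized on a vanishing fraction of the chain. The dynamics is then localized as well: summing (iii) over the eigenvectors gives, w.o.p.,
\[
\sup_{t\in\R}\big|e^{it\ch}(m,n)\big|\le100N\exp\big(-|m-n|/N^{(\alpha-1)_++\ep}\big).
\]
\end{remark}

\begin{remark}[A comparison with \cite{SKVL}]
Corollary~\ref{cor} also shows that the localization length diverges with $N$ as soon as $\alpha>1$. Likewise, by \eqref{eq:flat}, the logarithm of the norm of the transfer matrix across the chain is $O(1+N^{2-\alpha+\ep})$ in the band \eqref{eq:window}. The Lyapunov exponent per site thus tends to $0$ there for every $\alpha>1$, and this limit cannot detect the transition. For $1<\alpha<2$ the eigenvectors are nevertheless localized, because $N^{\alpha-1}$ is negligible compared with $N$.
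\end{remark}

\end{document}
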